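\documentclass[12pt,leqno,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
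\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Anosov's conjecture and very general foliations]{Anosov's conjecture fails for very general polynomial foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anosov's conjecture predicts that the leaves of a generic polynomial foliation of the plane are discs, apart from countably many annuli. We disprove, in every degree $d\ge2$, the form of the conjecture in which the exceptional foliations lie in countably many proper algebraic subsets. For foliations of $\bC^2$ of degree $d\ge3$, countably many closed analytic subsets of a Zariski open set do not suffice either. The form asking only for full measure remains open; in $\bC^2$ we show that it is equivalent to the residual form and to the dense form.
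\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A polynomial $1$-form $\omega=A\,dx+B\,dy$ defines a foliation by complex curves on the complement of its zero set in $\bC^2$. Let $\cA_d$ be the space of forms with $\deg A,\deg B\le d$, and let
\[
\cW_d:=\cA_d\oplus\{R\cdot(x\,dy-y\,dx)\mid R \text{ homogeneous of degree } d\}=H^0(\bP^2,\Omega^1(d+2)).
\]
The sections with finitely many zeros form the Zariski open set $\Fol(d)\subset\bP(\cW_d)$ of foliations of degree $d$ on $\bP^2$. We assume throughout that $d\ge2$. The first result on the leaves of a typical foliation is due to Jouanolou \cite{Jo}: \emph{outside a countable union of proper algebraic subsets of $\Fol(d)$, no leaf is algebraic.}

Much less is known about the topology of the leaves. We say that a foliation has \emph{property} (A) if all its leaves are simply connected, except for at most countably many which are homeomorphic to annuli. A conjecture attributed to Anosov, see \cite[Problem 8.10]{Il4}, asserts that generic foliations have property (A). Its strength depends on the meaning given to ``generic''. The version recorded in \cite[\S1]{FJ} takes the meaning of Jouanolou's theorem, and implies in particular:

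\smallskip
\emph{Property {\rm(A)} holds outside a countable union of proper algebraic subsets of $\Fol(d)$.}
\smallskip

Firsova \cite{Fi} established (A) for generic analytic foliations of $\bC^2$, where perturbations of arbitrary degree are available. In fixed degree, (A) holds near the Jouanolou foliation, by Alvarez and Deroin \cite{AD} for $d=2$ and by Gehlawat \cite{Ge} for all $d$. In the other direction, Goncharuk and Kudryashov \cite{GK} found a dense subset of $\cA_d$ whose members have a leaf with at least $\frac{(d+1)(d+2)}2-4$ handles. This does not decide the question, since a countable union of algebraic subsets may be dense, and since $\cA_d$ is itself a proper subspace of $\cW_d$.

We show here that the above statement is false in every degree.

\begin{theorem}\label{t:main}
Let $d\ge2$. Outside any countable union of proper algebraic subsets of $\Fol(d)$ there is a foliation with a leaf of positive genus.
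\end{theorem}

This is a special case of the next result, which allows real algebraic conditions and gives many handles.

\begin{theorem}\label{t:genus}
Let $d\ge2$ and let $\cW$ be either $\cW_d$ or $\cA_d$. Outside any countable union of proper real algebraic subsets of $\cW$ there is a form with a leaf of genus at least
\[
g_d:=\left\lfloor\frac{(d-1)(d+2)}4\right\rfloor .
\]
\end{theorem}

These forms are perturbations of exact forms, studied through Abelian integrals as in Ilyashenko's work \cite{Il1}. The handles persist along a germ of analytic set, and we use the monodromy of plane curves to prove that this germ is Zariski dense.

In $\bC^2$ the phenomenon occurs in every open set of parameters, and it rules out global analytic conditions too.

\begin{theorem}\label{t:dense}
Let $d\ge3$, let $\cV\subset\cA_d$ be a non-empty Zariski open set, and let $Z_1,Z_2,\dots$ be proper closed complex analytic subsets of $\cV$. Then the forms in $\cV\setminus\bigcup_jZ_j$ having a leaf with first Betti number $b_1\ge2$ are dense in $\cA_d$.
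\end{theorem}

As in \cite{GK}, the cycles come from common fixed points of holonomy maps of the line at infinity. What we add is that braid monodromy gives the resulting hypersurface infinitely many branches along a subvariety of codimension two.

Our theorems do not settle the conjecture when ``generic'' refers to Lebesgue measure or to Baire category. We complete the picture in $\bC^2$ by the following consequence of Ilyashenko's theorem on the absence of vanishing cycles \cite{Il2,Il3}, which may be known to specialists.

\begin{theorem}\label{t:structure}
The set $\cE_d\subset\cA_d$ of forms without property {\rm(A)} is a countable union of connected, locally closed complex submanifolds. Hence $\cE_d$ either has non-empty interior, or is meagre and of measure zero.
\end{theorem}

Theorem \ref{t:dense} says that, for $d\ge3$, these local pieces cannot all be enclosed in proper closed analytic sets.

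\section{Persistence of subsurfaces and the Fermat example}\label{s:example}

From now on $\cW$ stands for $\cW_d$ or $\cA_d$, and leaves are taken in $\bC^2$. Let $L_0$ be a leaf of $\omega_0\in\cW$. A \emph{subsurface} of $L_0$ is a compact connected surface $K\subset L_0$ with smooth boundary. A leaf has genus at least $g$ if it contains a subsurface of genus $g$.

Choose open neighborhoods $K\subset K''\Subset K'\Subset L_0$ which deformation retract onto $K$. Since $L_0$ is an open Riemann surface, there is a holomorphic map $N:L_0\to\bC^2$ with $\omega_0(N)=1$. For a small disc $\Delta\ni0$, the map $(q,t)\mapsto q+tN(q)$ identifies $K'\times\Delta$ with an open subset of $\bC^2$.

Fix $p\in K$. For $(\omega,t)$ close to $(\omega_0,0)$, a given loop $c$ in $K'$ based at $p$ lifts to a path in a leaf of $\omega$, going from $(p,t)$ to some point $(p,h_c(\omega,t))$. The \emph{holonomy} $h_c$ is holomorphic, and its germ at $(\omega_0,0)$ depends only on the homotopy class of $c$.

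\begin{definition}\label{d:persistence}
The \emph{persistence set} $Z_K$ is the analytic set defined near $(\omega_0,0)$ by the equations $h_c(\omega,t)=t$, where $c$ runs over a finite set of generators of $\pi_1(K,p)$.
\end{definition}

The name is justified by the following standard fact.

\begin{lemma}\label{l:lift}
If $(\omega,t)\in Z_K$ is close enough to $(\omega_0,0)$, then the leaf of $\omega$ through $(p,t)$ contains the graph of a holomorphic function $K''\to\Delta$ with value $t$ at $p$. This function tends uniformly to $0$ as $(\omega,t)\to(\omega_0,0)$. In particular the leaf contains a subsurface $K_{\omega,t}$ diffeomorphic to $K$.
\end{lemma}

\begin{proof}
Near $K'\times\{0\}$ the leaves are the solutions of a first order differential equation, which has the zero solution when $\omega=\omega_0$. Pull it back to the universal covering of $K'$. Let $R$ be a relatively compact domain there, which contains a lift $\tilde p$ of $p$ and whose projection contains $K''$. Only finitely many deck transformations $c$ satisfy $cR\cap R\ne\emptyset$. For $(\omega,t)$ close to $(\omega_0,0)$, the solution $\sigma$ with $\sigma(\tilde p)=t$ exists and is small on a simply connected domain containing all these sets $cR$. If moreover $(\omega,t)\in Z_K$, then the solutions $\sigma\circ c$ and $\sigma$ agree at $\tilde p$, hence on $R$. Therefore $\sigma_{|R}$ descends.
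\end{proof}

Let $\cP$ be the space of polynomials $H(x,y)$ of degree at most $d+1$. Let $\cP^\circ\subset\cP$ be the Zariski open set where $H$ defines a smooth projective curve $\overline C_H$ of degree $d+1$ transverse to the line at infinity. The affine curves $C_H:=\{H=0\}$ form a locally trivial fibration over $\cP^\circ$, and $C_H$ is a leaf of $dH\in\cA_d$. We put $V_H:=H_1(C_H,\bC)$ and consider the \emph{period map}
\[
\pi_H:V_H\to\cW^*,\qquad \pi_H(c)(\eta):=\int_c\eta .
\]

\subsection*{The Fermat example}
Let $H_0:=x^{d+1}+y^{d+1}-1$ and $\zeta:=e^{2\pi i/(d+1)}$. The maps $\alpha(x,y)=(\zeta x,y)$ and $\beta(x,y)=(x,\zeta y)$ preserve $C_{H_0}$. Let $e\subset C_{H_0}$ be the arc from $(0,1)$ to $(1,0)$ in the positive real quadrant. Since $\alpha$ fixes one end of $e$ and $\beta$ fixes the other, the chain $c:=(1-\alpha)(1-\beta)e$ is a cycle.

Consider the $d(d+1)/2$ forms
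\[
\eta_{a,b}:=x^{a-1}y^b\,dx\in\cA_d,\qquad a,b\ge1,\quad a+b\le d+1 .
\]
They satisfy $\alpha^*\eta_{a,b}=\zeta^a\eta_{a,b}$ and $\beta^*\eta_{a,b}=\zeta^b\eta_{a,b}$, whence
\[
\int_c\eta_{a,b}=(1-\zeta^a)(1-\zeta^b)\int_0^1x^{a-1}(1-x^{d+1})^{b/(d+1)}\,dx\ne0 .
\]
Their classes in $H^1(C_{H_0},\bC)$ are thus non-zero and belong to distinct characters, so they are linearly independent. As the rank is lower semi-continuous, we obtain:
\begin{equation}\label{eq:rank}
\rank\pi_H\ge\frac{d(d+1)}2\ge2g_d+1\qquad\text{for all $H$ close to $H_0$.}
\end{equation}

\section{Preliminary results}\label{s:prelim}

Write $g:=g_d$, and let $\langle\cdot,\cdot\rangle$ be the intersection form on $V_H$, which is degenerate. A tuple $\mathbf c=(a_1,b_1,\dots,a_g,b_g)\in V_H^{2g}$ is called \emph{standard} if $\langle a_i,b_j\rangle=\delta_{ij}$ and $\langle a_i,a_j\rangle=\langle b_i,b_j\rangle=0$. Standard tuples form an algebraic set $\cT_H$. It is non-empty because $g$ does not exceed the genus $d(d-1)/2$ of $\overline C_H$.

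Let $\Gamma_H\subset GL(V_H)$ be the monodromy group of the fibration over $\cP^\circ$. The next lemma is a form of the density results of Deligne \cite[\S4.4]{De} and Janssen \cite{Ja}. We include the short proof.

\begin{lemma}\label{l:orbit}
For $H\in\cP^\circ$, every $\Gamma_H$-orbit in $\cT_H$ is Zariski dense in $\cT_H$.
\end{lemma}

\begin{proof}
Since $\cP^\circ$ is connected, we may take $H=H_0$. Let $G$ be the Zariski closure of $\Gamma_H$, and put $T_{v,s}(x):=x+s\langle x,v\rangle v$. The set
\[
D:=\{v\in V_H\mid T_{v,s}\in G\text{ for all }s\in\bC\}
\]
is a closed $G$-invariant cone.

The curve $C_{H_0}$ is the Milnor fibre of $x^{d+1}+y^{d+1}$. Adding a small generic linear form produces a basis of $V_H$ made of vanishing cycles $\delta_i$. Their Picard--Lefschetz transformations lie in $\Gamma_H$, and their intersection graph is connected, see \cite[Chapters 2 and 3]{AGV}. Taking powers of these transformations, we get $\delta_i\in D$.

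If $u,v\in D$ and $\langle u,v\rangle\ne0$, then $v+\bC u=\{T_{u,s}(v)\mid s\in\bC\}\subset D$, and so $\bC u+\bC v\subset D$. As $D$ is closed, it follows that $S+\bC v\subset D$ whenever $S\subset D$ is a linear subspace and $v\in D$ is not orthogonal to $S$. Adding the $\delta_i$ one at a time along the connected graph gives $D=V_H$.

It remains to see that the maps $T_{v,s}$ generate a group acting transitively on $\cT_H$. If $\langle u,u'\rangle\ne0$, then some $T_{u'-u,s}$ sends $u$ to $u'$. Let $\langle a,b\rangle=\langle a',b'\rangle=1$. We first move $a$ to $a'$, passing through a vector orthogonal to neither. So assume $a=a'$. We then move $b$ to $b'$, directly if $\langle b,b'\rangle\ne0$, and through $a+b$ otherwise. These last moves fix $a$. We conclude by induction in the orthogonal complement of $\bC a'+\bC b'$.
\end{proof}

Let $\cT_H^\circ\subset\cT_H$ be the Zariski open set of tuples whose $2g$ images under $\pi_H$ are linearly independent. For $\mathbf c\in\cT_H^\circ$, let $\Ann(\mathbf c)\subset\cW$ be the subspace of forms with zero periods along all entries of $\mathbf c$. It has codimension $2g$. Theorem \ref{t:genus} rests on the following result.

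\begin{proposition}\label{p:dense}
Let $H\in\cP^\circ$ satisfy $\rank\pi_H\ge2g+1$, and let $O\subset\cT_H$ be a $\Gamma_H$-orbit. Then $O\cap\cT_H^\circ\ne\emptyset$, and the union of the subspaces $\Ann(\mathbf c)$, $\mathbf c\in O\cap\cT^\circ_H$, is Zariski dense in $\cW$.
\end{proposition}

\begin{proof}
We first find a form in $\cA_d$ with a non-zero residue on $\overline C_H$. At a point at infinity other than $[0:1:0]$, the curve has an expansion
\[
y=\lambda x+\mu+c_kx^{-k}+c_{k+1}x^{-k-1}+\cdots,\qquad k\ge1,\quad c_k\ne0 .
\]
It meets the line $y=\lambda x+\mu$ there with multiplicity $k+1$, so $k\le d$ by B\'ezout's theorem. The form $x^{k-1}y\,dx\in\cA_d$ has residue $-c_k$. Consequently the forms with a non-zero residue at this point are dense in $\cW$.

Let $\eta$ be such a form, and let $V_\eta\subset V_H$ be the hyperplane where its periods vanish. The small loop around the point at infinity is not in $V_\eta$, and it is homologous to zero in $\overline C_H$. Hence $V_\eta$ maps onto $H_1(\overline C_H,\bC)$, and the intersection form has rank at least $2g$ on $V_\eta$. We also have $\dim\pi_H(V_\eta)\ge2g$. A general subspace of $V_\eta$ of dimension $2g$ is therefore non-degenerate, and $\pi_H$ is injective on it. A symplectic basis of this subspace is a tuple $\mathbf c\in\cT_H^\circ$ with $\eta\in\Ann(\mathbf c)$.

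In particular $\cT_H^\circ\ne\emptyset$, and $O\cap\cT_H^\circ$ is Zariski dense in $\cT_H^\circ$ by Lemma \ref{l:orbit}. The spaces $\Ann(\mathbf c)$ form an algebraic vector bundle over $\cT_H^\circ$. A polynomial on $\cW$ vanishing on the fibres over $O\cap\cT_H^\circ$ must then vanish on all fibres. So it vanishes at every $\eta$ as above, and it is zero.
\end{proof}

The passage from complex to real algebraic sets is automatic:

\begin{lemma}\label{l:real}
Let $\cN$ be a connected complex manifold and let $\Phi:\cN\to\cW$ be a holomorphic map with Zariski dense image. Then $\Phi(\cN)$ is not contained in a countable union of proper real algebraic subsets of $\cW$.
\end{lemma}

\begin{proof}
Otherwise, Baire's theorem and the identity principle give a non-zero polynomial $P$ such that $P(\Phi(a),\overline{\Phi(a)})=0$ for all $a\in\cN$. The function $P(\Phi(a),\overline{\Phi(a')})$ is holomorphic in $a$, antiholomorphic in $a'$, and zero on the diagonal, so it vanishes identically. Zariski density, applied to each of the two variables, yields $P=0$.
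\end{proof}

Finally, call a subsurface $K$ of a leaf $L$ \emph{essential} if no component of $\partial K$ bounds a disc in $L$. For fibres of a Stein submersion, the lower semi-continuity of $b_1$ was obtained from Runge domains by Joi\c ta and Tib\u ar \cite[\S3]{JT}. Leaves need not be closed, and for them we combine this kind of count with Ilyashenko's argument against vanishing cycles \cite{Il2,Il3}.

\begin{proposition}\label{p:semicont}
Let $K$ be an essential subsurface of a leaf $L_0$ of $\omega_0$. If $(\omega,t)\in Z_K$ is close enough to $(\omega_0,0)$, then the leaf $L$ of $\omega$ through $(p,t)$ satisfies $b_1(L)\ge b_1(K)$.
\end{proposition}

\begin{proof}
We claim that $K_{\omega,t}$ is essential in $L$. If not, there are a sequence $(\omega_j,t_j)\to(\omega_0,0)$ in $Z_K$ and a component $\beta$ of $\partial K$ whose lifts bound discs in the corresponding leaves. Let $S\Subset K''$ be a thin open annulus around $\beta$, and let $s_j:S\to\bC^2$ be the lift given by Lemma \ref{l:lift}. The union of $s_j(S)$ with the disc bounded by $s_j(\beta)$ is an open disc $D_j$. By the maximum principle, all the $D_j$ lie in a fixed ball.

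Fix $q\in\beta$ and choose Riemann maps $f_j:\bD\to D_j$ with $f_j(0)=s_j(q)$. Put $\iota_j:=f_j^{-1}\circ s_j$. After extracting a subsequence, $f_j\to f$ and $\iota_j\to\iota$ locally uniformly. Since $\iota(q)=0$, we have $\iota(S)\subset\bD$, and $f\circ\iota$ is the inclusion of $S$. In particular $\iota$ is injective and $f$ is not constant.

Let $X_j=B_j\partial_x-A_j\partial_y$, where $\omega_j=A_j\,dx+B_j\,dy$. We have $f_j'=k_j\cdot X_j\circ f_j$ for some holomorphic functions $k_j$ on $\bD$. These converge locally uniformly on $\iota(S)$, where $X_0\circ f\ne0$. By the maximum principle they converge to some $k$ near the closed disc $\Omega$ bounded by $\iota(\beta)$. Thus $f'=k\cdot X_0\circ f$ near $\Omega$. A non-constant solution of this equation cannot pass through a zero of $X_0$, by uniqueness. Hence $f$ maps $\Omega$ into the leaf $L_0$. The simple curve $\beta$ is then contractible in $L_0$ and bounds a disc there. This contradiction proves the claim.

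Let $\widehat K$ be the union of $K_{\omega,t}$ and of the relatively compact components of its complement in $L$. None of them is a disc, so $\chi(\widehat K)\le\chi(K)$. Both surfaces have non-empty boundary, whence $b_1(\widehat K)\ge b_1(K)$. Since $L\setminus\widehat K$ has no relatively compact component, $H_1(\widehat K,\bZ)$ injects into $H_1(L,\bZ)$, and the inequality follows.
\end{proof}

\section{Proof of Theorem \ref{t:genus}}\label{s:genus}

We construct a connected family of forms having a leaf of genus at least $g$, and then prove that no non-zero polynomial vanishes on it.
\bigskip

\noindent
{\bf Step 1.}
Choose a subsurface $K\subset C_{H_0}$ of genus $g$ with connected boundary, and generators $c_1,\dots,c_{2g}$ of $\pi_1(K,p)$ whose homology classes form a standard tuple $\mathbf c$. The elements of $\Gamma_{H_0}$ are induced by diffeomorphisms of $C_{H_0}$. By \eqref{eq:rank} and Proposition \ref{p:dense}, after applying one of them we may assume that $\mathbf c\in\cT^\circ_{H_0}$.

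We use the notation of \S\ref{s:example} with $\omega_0=dH_0$, and set
\[
\Phi:\cP\times\cW\times\bC\to\cW,\qquad\Phi(H,\eta,\varepsilon):=dH+\varepsilon\eta .
\]
For $H$ close to $H_0$, the function $t\mapsto H(p,t)$ is injective on a fixed small disc, where it has a zero $t_H$. For $(H,\eta,\varepsilon)$ close to $(H_0,0,0)$, let $\tilde c_i$ be the lift of $c_i$ to the leaf of $dH+\varepsilon\eta$ starting at $(p,t_H)$. The functions
\[
E_i(H,\eta,\varepsilon):=\int_{\tilde c_i}\eta
\]
are holomorphic. Since $dH=-\varepsilon\eta$ along $\tilde c_i$, the value of $H$ at the end point of $\tilde c_i$ is $-\varepsilon E_i$. So $\tilde c_i$ is closed whenever $E_i=0$.

For $\varepsilon=0$, the paths $\tilde c_i$ are loops in $C_H$ representing the transport $\mathbf c(H)$ of $\mathbf c$, and the $E_i$ are the periods of $\eta$ along them. As $\mathbf c\in\cT^\circ_{H_0}$, the derivative of $(E_1,\dots,E_{2g})$ with respect to $\eta$ is surjective at $(H_0,0,0)$. The equations $E_1=\dots=E_{2g}=0$ thus define near this point a connected manifold $\cN$, on which $(H,\varepsilon)$ is a submersion. If $\cN$ is small enough, Lemma \ref{l:lift} shows that every form in $\Phi(\cN)$ has a leaf containing a copy of $K$.
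\bigskip

\noindent
{\bf Step 2.}
Suppose that a non-zero polynomial $P$ on $\cW$ vanishes on $\Phi(\cN)$. Since $\Phi$ is surjective, we may write
\[
P(dH+\varepsilon\eta)=\varepsilon^k\bigl(Q(H,\eta)+\varepsilon\,Q_1(H,\eta,\varepsilon)\bigr),
\]
where $Q,Q_1$ are polynomials and $Q\ne0$. The points with $\varepsilon\ne0$ are dense in $\cN$, so the second factor vanishes on $\cN$. Setting $\varepsilon=0$, we get:
\begin{equation}\label{eq:Q}
Q(H,\eta)=0\qquad\text{for $(H,\eta)$ close to $(H_0,0)$ with $\eta\in\Ann(\mathbf c(H))$.}
\end{equation}

The tuple $\mathbf c(H)$ is defined on the whole universal covering of $\cP^\circ$, and its periods are holomorphic there. It belongs to $\cT_H^\circ$ outside a proper analytic subset, whose complement is connected. Over this complement the spaces $\Ann(\mathbf c(H))$ form a holomorphic vector bundle. By \eqref{eq:Q} and the identity principle, $Q$ vanishes on its total space.

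Hence, for every $H\in\cP^\circ$, there is a $\Gamma_H$-orbit $O\subset\cT_H$ such that $Q(H,\cdot)$ vanishes on $\Ann(\mathbf c')$ for all $\mathbf c'\in O\cap\cT_H^\circ$. By \eqref{eq:rank} and Proposition \ref{p:dense}, $Q(H,\cdot)=0$ for all $H$ close to $H_0$. This contradicts $Q\ne0$.

Therefore $\Phi(\cN)$ is Zariski dense, and Lemma \ref{l:real} completes the proof. \qed

\medskip

To deduce Theorem \ref{t:main}, apply Theorem \ref{t:genus} in $\cW_d$ to the cones over the given algebraic subsets and over $\bP(\cW_d)\setminus\Fol(d)$. The subsurface of genus $g_d\ge1$ obtained in $\bC^2$ lies in a leaf of the foliation of $\bP^2$.

\section{Proof of Theorem \ref{t:dense}}\label{s:dense}

Let $d\ge3$ and let $U\subset\cV$ be a non-empty open set. We must find a form in $U\setminus\bigcup_jZ_j$ having a leaf with $b_1\ge2$.
\bigskip

\noindent
{\bf Step 1.}
We recall the holonomy of the line at infinity, see \cite[\S28]{IY}. Write $\omega=P\,dy-Q\,dx$. In the coordinates $z=1/x$, $u=y/x$, the leaves satisfy
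\begin{equation}\label{eq:infinity}
\frac{dz}{du}=\frac{z\widetilde P}{u\widetilde P-\widetilde Q},\qquad
\widetilde P:=z^dP\Bigl(\frac1z,\frac uz\Bigr),\quad\widetilde Q:=z^dQ\Bigl(\frac1z,\frac uz\Bigr).
\end{equation}
Put $p(u):=\widetilde P(0,u)$ and $r(u):=up(u)-\widetilde Q(0,u)$. After shrinking $U$, we may assume that for $\omega\in U$ the polynomial $r$ has $d+1$ distinct roots, all lying in a fixed disc $D=\{|u|<\rho\}$.

Let $\cA^\sharp$ be the manifold of all forms in $\cA_d$ with this property, together with an ordering $u_1,\dots,u_{d+1}$ of the roots. The projection $\cA^\sharp\to\cA_d$ is locally biholomorphic. We have
\[
\frac pr=\sum_j\frac{\lambda_j}{u-u_j},\qquad\lambda\in\Lambda:=\Bigl\{\lambda\in\bC^{d+1}\Bigm|\sum_j\lambda_j=1\Bigr\}.
\]
The roots, the residues $\lambda_j$ and the leading coefficient of $r$ may be prescribed freely, and they determine the terms of degree $d$ of $\omega$. Thus
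\begin{equation}\label{eq:product}
\cA^\sharp=\Conf\times\Lambda\times\bC^*\times\cA_{d-1},
\end{equation}
where $\Conf$ is the space of ordered configurations of $d+1$ points of $D$.

Take $u_*=i\rho$ as base point. For a real configuration $u_1<\dots<u_{d+1}$, let $\gamma_j$ be the loop which follows the segment from $u_*$ towards $u_j$, turns once around $u_j$ and returns. Transporting these loops from one such configuration, we get free generators of $\pi_1(\overline D\setminus\{u_j\},u_*)$ at each point of the universal covering $\widetilde\cA$ of $\cA^\sharp$. To a word $w$ in the $\gamma_j$, equation \eqref{eq:infinity} associates the holonomy germ
\[
h_w(z)=\nu_wz+b_wz^2+\cdots,
\]
which depends holomorphically on the point of $\widetilde\cA$. We compose loops so that $w\mapsto h_w$ is a homomorphism. Then $\nu_{\gamma_j}=e^{2\pi i\lambda_j}$, and for words with $\nu_w=\nu_{w'}=1$ one has:
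\begin{equation}\label{eq:b}
b_{ww'}=b_w+b_{w'},\qquad b_{vwv^{-1}}=\nu_v^{-1}b_w\quad\text{for every word }v .
\end{equation}

\begin{lemma}\label{l:commutator}
The functions $b_{[\gamma_1,\gamma_2]}$ and $b_{[\gamma_3,\gamma_4]}$ do not vanish identically on $\widetilde\cA$.
\end{lemma}

\begin{proof}
Take the initial real configuration and $\lambda_j=1/(d+1)$ for all $j$. Let the lower order terms of $(P,Q)$ be $(x^{d-1},x^{d-2}y)$. Then \eqref{eq:infinity} becomes $dz/du=z(p+z)/r$. With $E(u):=\prod_j(u-u_j)^{\lambda_j}$, this reads
\[
\frac d{du}\Bigl(\frac Ez\Bigr)=-\frac Er .
\]
In the coordinate $E(u_*)/z$, the holonomy of $\gamma_j$ is therefore the affine map with multiplier $e^{-2\pi i\lambda_j}\ne1$ and fixed point $I_j:=\int_{u_*}^{u_j}(E/r)\,du$. The integrand has constant argument on each interval $(u_j,u_{j+1})$, so $I_j\ne I_{j+1}$. The commutator of two consecutive such maps is then a non-trivial translation, which means that $b_{[\gamma_j,\gamma_{j+1}]}\ne0$.
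\end{proof}
\medskip

\noindent
{\bf Step 2.}
We now construct a hypersurface. By Lemma \ref{l:commutator}, there is a point $a_0\in\widetilde\cA$ over $U$ at which
\[
\lambda\in\bQ(i)^{d+1},\qquad\Im(\lambda_1+\lambda_2)\ne0,\qquad b_{[\gamma_1,\gamma_2]}\,b_{[\gamma_3,\gamma_4]}\ne0 .
\]
We identify a neighborhood of $a_0$ with an open subset of $\cA^\sharp$, and with an open subset of $U$.

The first condition provides integers $m_1,\dots,m_4,n,n'$, with $(m_1,m_2)\ne0$ and $(m_3,m_4)\ne0$, such that the functions
\[
s:=m_1\lambda_1+m_2\lambda_2-n,\qquad s':=m_3\lambda_3+m_4\lambda_4-n'
\]
vanish at $a_0$. The second condition gives $m_1\ne m_2$, and this implies that $ds$ and $ds'$ are linearly independent on $\Lambda$. By \eqref{eq:product}, $\Sigma:=\{s=s'=0\}$ is a connected closed submanifold of $\cA^\sharp$, and we may write $\cA^\sharp=\bC^2_{s,s'}\times\Sigma$.

Consider the words
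\[
w:=\gamma_1^{m_1}\gamma_2^{m_2}[\gamma_1,\gamma_2]^e,\qquad
w':=\gamma_3^{m_3}\gamma_4^{m_4}[\gamma_3,\gamma_4]^{e'} .
\]
They have $\nu_w=e^{2\pi is}$ and $\nu_{w'}=e^{2\pi is'}$. By \eqref{eq:b} and the third condition, we can choose $e,e'\in\{0,1\}$ so that $b_w$ and $b_{w'}$ are non-zero at $a_0$.

Apply the implicit function theorem to $(h_w(z)-z)/z=\nu_w-1+b_wz+\cdots$. Near $a_0$ we obtain a fixed point $z_w$ of $h_w$, with multiplier $\mu$, both holomorphic in the parameters:
\begin{equation}\label{eq:fixed}
z_w=-\frac{2\pi i\,s}{b_w}+O(s^2),\qquad\mu=1-2\pi i\,s+O(s^2).
\end{equation}
We define $z_{w'}$ and $\mu'$ in the same way. The equation $z_w=z_{w'}$ defines near $a_0$ a connected smooth hypersurface $\cH$, which has the form
\begin{equation}\label{eq:slope}
s=\theta(a)\,s'+O(s'^2),\qquad a\in\Sigma,\qquad\text{where }\theta:=(b_w/b_{w'})_{|\Sigma}.
\end{equation}
\medskip

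\noindent
{\bf Step 3.}
We continue the slope $\theta$ along $\Sigma$. A suitably ordered product $\delta$ of $\gamma_1$ and $\gamma_2$ is represented by a simple loop enclosing exactly $u_1$ and $u_2$. The full twist of these two points inside that loop is a closed path in $\Conf$. With the appropriate orientation, it transports $\gamma_1,\gamma_2$ to their conjugates by $\delta$ and leaves the other generators unchanged. Keeping the other factors of \eqref{eq:product} constant, we regard it as a loop in $\Sigma$.

Along this loop, $w$ becomes $\delta w\delta^{-1}$ and $w'$ is unchanged. By \eqref{eq:b}, the germs
\begin{equation}\label{eq:branches}
\nu_\delta^{-k}\,\theta,\qquad k\in\bZ,
\end{equation}
are all analytic continuations of $\theta$. Near $a_0$ their values are pairwise distinct, because $\theta\ne0$ and $|\nu_\delta|=e^{-2\pi\Im(\lambda_1+\lambda_2)}\ne1$. In particular $\theta$ is not constant.

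\begin{lemma}\label{l:notclosed}
No proper closed analytic subset of $\cV$ contains $\cH$.
\end{lemma}

\begin{proof}
Let $\cV^\sharp\subset\cA^\sharp$ be the preimage of $\cV$, and let $\Sigma^\circ:=\Sigma\cap\cV^\sharp$. This is the complement in $\Sigma$ of a proper analytic subset. So $\Sigma^\circ$ is connected, and the above loop may be deformed into it.

Suppose the lemma fails. Then $\cH$ lies in a nowhere dense closed analytic subset $Z$ of $\cV^\sharp$. Blow up $\cV^\sharp$ along $\Sigma^\circ$. The exceptional divisor is $\Sigma^\circ\times\bP^1$, with $[s:s']$ as coordinate on $\bP^1$. The closure of $Z\setminus\Sigma^\circ$ meets it in a closed analytic set $Y$ of dimension less than $\dim Z$. Thus $Y$ is nowhere dense in $\Sigma^\circ\times\bP^1$.

By \eqref{eq:slope}, $Y$ contains the graph of $\theta$ near $a_0$. The map $a\mapsto(a,[b_w:b_{w'}])$ is holomorphic on the connected open subset $\{b_{w'}\ne0\}$ of the universal covering of $\Sigma^\circ$. By the identity principle, it sends all of this subset into $Y$. Hence $Y$ contains the graphs of all the germs \eqref{eq:branches}. For every $a\in\Sigma$ close to $a_0$, the analytic set $Y\cap(\{a\}\times\bP^1)$ is then infinite, so it equals $\{a\}\times\bP^1$. This is impossible, since $Y$ is nowhere dense.
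\end{proof}

We can now conclude. For $(k,k')\in\bZ^2\setminus\{0\}$, formulas \eqref{eq:fixed} and \eqref{eq:slope} give on $\cH$:
\[
\mu^k\mu'^{\,k'}=1-2\pi i\,(k\theta+k')\,s'+O(s'^2).
\]
As $\theta$ is not constant, the equation $\mu^k\mu'^{\,k'}=1$ defines a proper analytic subset of $\cH$. The sets $\Sigma\cap\cH$ and $Z_j\cap\cH$ are proper analytic subsets too, the latter by Lemma \ref{l:notclosed}. Baire's theorem yields a form $\omega\in\cH$, arbitrarily close to $a_0$, which avoids all these sets.

For this form $z_w=z_{w'}\ne0$. The leaf $L$ through $(z,u)=(z_w,u_*)$ therefore lies in $\bC^2$ and contains closed lifts of $w$ and $w'$. The derivative of the holonomy is a homomorphism $H_1(L,\bZ)\to\bC^*$. Its image contains the multiplicatively independent numbers $\mu$ and $\mu'$, so $b_1(L)\ge2$. \qed

\section{Proof of Theorem \ref{t:structure}}\label{s:structure}

Let $j\in\{1,2\}$. A leaf with $b_1\ge j$ contains an essential subsurface with $b_1\ge j$. Indeed, take a subsurface carrying $j$ independent homology classes, and add to it the relatively compact components of its complement.

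For $k\ge1$, let $\cM_k$ be the set of tuples $(\omega,c_1,\dots,c_k)$, where $\omega\in\cA_d$ and the $c_i$ are loops freely generating $\pi_1(K,p)$ for some essential subsurface $K$ of a leaf of $\omega$. With the uniform distance on loops in $\bC^2$, this is a separable metric space.

Fix a point $(\omega_0,c_1,\dots,c_k)\in\cM_k$ and a corresponding $K$. By Proposition \ref{p:semicont}, we may regard $Z_K$ as a closed analytic subset of a product $U_K\times\Delta_K$ of a ball and a disc, so small that every point of $Z_K$ gives a leaf with $b_1\ge k$. Consider another point of $\cM_k$, close enough to the fixed one, with form $\omega$. Its loops run through the same chains of flow boxes as the $c_i$. Hence the leaf containing them passes through a point $(p,t)$ with $(\omega,t)\in Z_K$.

By Lindel\"of's theorem, countably many of these sets $Z_{K_i}\subset U_i\times\Delta_i$ suffice for all $k$. More precisely, for $j\in\{1,2\}$, every leaf with $b_1\ge j$ of every form in $\cA_d$ arises from a point of some $Z_{K_i}$ with $b_1(K_i)\ge j$.

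Let $X_i$ be the projection of $Z_{K_i}$ to $U_i$, and let $Y_i$ be the analytic set of those $\omega\in U_i$ for which $\{\omega\}\times\Delta_i\subset Z_{K_i}$. We claim that
\begin{equation}\label{eq:union}
\cE_d=\bigcup_{b_1(K_i)\ge2}X_i\ \cup\ \bigcup_iY_i .
\end{equation}
A form in the first union has a leaf with $b_1\ge2$. A form in $Y_i$ has uncountably many leaves which are not simply connected, since a leaf meets a transversal in a countable set. Conversely, suppose that $\omega$ lies in neither union. Then all its leaves have $b_1\le1$, so each of them is simply connected or an annulus. Moreover the fibre of each $Z_{K_i}$ over $\omega$ is discrete, so there are only countably many annuli. This proves \eqref{eq:union}.

By stratification and the rank theorem, the image of an analytic set under a holomorphic map is a countable union of connected, locally closed complex submanifolds. So the same holds for $\cE_d$. Each of these submanifolds is either open, or nowhere dense and of measure zero. \qed

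\section{Some consequences}\label{s:conseq}

A field automorphism $\sigma$ of $\bC$ acts on the coefficients of a form $\omega$ and yields a conjugate form $\omega^\sigma$. Call $\omega\in\cW$ \emph{transcendental} if its coordinates in a basis defined over $\bQ$ are algebraically independent over $\bQ$. Having an algebraic leaf is a property invariant under conjugation. The topology of the leaves behaves differently.

\begin{corollary}\label{c:galois}
\begin{enumerate}[\rm(a)]
\item For $d\ge2$, every transcendental form in $\cW_d$ has a conjugate which defines a foliation of $\bP^2$ without algebraic leaves and with a leaf of genus at least $g_d$.
\item For $d\ge3$ and any transcendental form in $\cA_d$, its conjugates which do not have property {\rm(A)} are dense in $\cA_d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Any two transcendental forms in $\cW$ are conjugate, as one sees by completing their coordinates to transcendence bases of $\bC$. The remaining forms make up a countable union of algebraic hypersurfaces. Part (a) then follows from Theorem \ref{t:genus}, applied to these hypersurfaces, to the complement of $\Fol(d)$ and to the exceptional sets of Jouanolou's theorem. Part (b) follows from Theorem \ref{t:dense} with $\cV=\cA_d$.
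\end{proof}

\begin{remark}
Transcendental forms are dense, so some of them lie in the open sets of \cite{AD,Ge} where (A) holds. Corollary \ref{c:galois}(a) thus gives, in every degree $d\ge2$, two conjugate foliations of $\bP^2$ of which one has property (A) and the other has a leaf with $g_d$ handles.
\end{remark}

\begin{corollary}\label{c:equiv}
For each $d\ge2$ the following statements are equivalent:
\begin{enumerate}[\rm(a)]
\item property {\rm(A)} holds on a dense subset of $\cA_d$;
\item it holds on a residual subset of $\cA_d$;
\item it holds almost everywhere in $\cA_d$;
\item it holds outside a countable union of locally closed complex submanifolds of positive codimension.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (d) implies (b) and (c), and each of these implies (a). By Theorem \ref{t:structure}, (a) implies (d).
\end{proof}

\begin{remark}
We do not know whether these equivalent statements are true. We also do not know whether Theorem \ref{t:dense} holds for $d=2$, since its proof uses four singular points at infinity.
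\end{remark}

\end{document}
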